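\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\F{{\mathbb F}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A majorant problem related to the Fourier restriction conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\sigma$ be a smooth compactly supported measure on a submanifold of $\R^d$. For even integers $q$, the Fourier extension operator maps $L^\infty(\sigma)$ to $L^q(\R^d)$ as soon as $\widehat\sigma\in L^q(\R^d)$. The restriction conjecture predicts the same for the sphere at every exponent. We show that, for each $q>2$ which is not an even integer, this majorant principle fails by a power on some polynomial hypersurface. It also fails on a four-dimensional quadratic surface in $\R^7$ with optimal Fourier decay, for which we find the exact range of exponents. The examples use a phase which short additive relations cannot detect, reminiscent of a construction of Bennett, Bez and Carbery.
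\end{abstract}
\maketitle

Write $e(s)=e^{2\pi is}$, and for a finite Borel measure $\nu$ on $\R^d$ put
\[
\widehat\nu(\zeta):=\int_{\R^d}e(-x\cdot\zeta)\,d\nu(x).
\]
By a \emph{smooth measure} on a smooth submanifold $S\subset\R^d$ we mean a nonzero measure $\sigma$ whose density with respect to surface measure is nonnegative, smooth and compactly supported. For $2<q<\infty$ consider the extension estimate
\begin{equation}\label{e:ext}
\|\widehat{f\sigma}\|_{L^q(\R^d)}\leq C\|f\|_{L^\infty(\sigma)}.
\end{equation}
The choice $f=1$ shows that a necessary condition is
\begin{equation}\label{e:int}
\widehat\sigma\in L^q(\R^d).
\end{equation}
The majorant problem for surfaces asks whether \eqref{e:int} is also sufficient. When $q$ is an even integer it is, by an argument of Hardy and Littlewood \cite{HL} which we recall in the Appendix. For the sphere, sufficiency for all $q$ is a form of Stein's restriction conjecture. Our main result is that, for general hypersurfaces, the even integers are the only exponents at which \eqref{e:int} suffices.

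\begin{theorem}\label{t:main}
Suppose that $q>2$ is not an even integer. Then there exist $d\in\mathbb N$, $\gamma>0$ and a real polynomial on $\R^{d-1}$ whose graph $S\subset\R^d$ passes through the origin and has the following properties.
\begin{enumerate}
\item[(i)] Every smooth measure $\sigma$ on $S$ satisfies $\widehat\sigma\in L^q(\R^d)$.
\item[(ii)] If the density of $\sigma$ is positive at the origin, then there is $c>0$ such that, for all large $\varrho$,
\[
\sup_{|f|\leq1}\int_{|\zeta|\leq\varrho}|\widehat{f\sigma}(\zeta)|^q\,d\zeta\geq c\varrho^{\gamma}.
\]
\end{enumerate}
\end{theorem}

By the closed graph theorem, (ii) yields a single bounded $f$ with $\widehat{f\sigma}\notin L^q$. The polynomials are explicit. For instance, let
\[
H(z):=(|z_1|^2-|z_2|^2,\,2z_1\overline{z_2})\in\R^3,\qquad z\in\C^2,
\]
be the Hopf map. For $17/5<q<7/2$ one may take
\begin{equation}\label{e:eight}
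S=\{(z,y,|y-H(z)|^{10}):z\in\C^2,\ y\in\R^3\}\subset\R^8.
\end{equation}

The Gaussian curvature of these hypersurfaces vanishes at the origin. In higher codimension no degeneracy is needed. Let $\F$ be $\C$ or the quaternions $\HH$, and let $b=\dim_\R\F$. For $n\geq2$ let $V$ be the real vector space of Hermitian $n\times n$ matrices over $\F$ with trace zero. Define
\begin{equation}\label{e:Q}
Q(z):=\tfrac12\Bigl(zz^*-\frac{|z|^2}{n}I\Bigr)\in V
\end{equation}
for column vectors $z\in\F^n$, and let $\Sigma\subset\F^n\times V$ be the graph of $Q$.

\begin{theorem}\label{t:quad}
Let $\sigma$ be a smooth measure on $\Sigma$, and let $2<q<\infty$. Then \eqref{e:int} holds whenever $q>2n-1+1/b$, but \eqref{e:ext} holds if and only if $q\geq2n$. If $n=2$ then moreover
\[
|\widehat\sigma(\zeta)|\leq C(1+|\zeta|)^{-\frac12\dim\Sigma}.
\]
\end{theorem}

For $\F=\C$ and $n=2$ the surface is linearly equivalent to the graph of $H$ in $\R^7$. Every nontrivial linear combination of its three quadratic forms is nondegenerate, and $\widehat\sigma$ decays at the fastest rate possible for a four-dimensional surface. By analogy with the sphere one would expect \eqref{e:ext} for all $q>2d/\dim\Sigma=7/2$. The true range is $q\geq4$. Thus the natural extension of the restriction conjecture to nondegenerate quadratic surfaces of higher codimension is false. For the theory of such surfaces see \cite{Christ} and \cite{Mock}.

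The implication from \eqref{e:int} to \eqref{e:ext} is known for the circle \cite{Fefferman}, for nondegenerate curves \cite{Drury}, \cite{ACK}, and for the cones in $\R^3$, $\R^4$ and $\R^5$ \cite{Barcelo}, \cite{Wolff}, \cite{OW}. A proof for the sphere in $\R^3$ is given in the recent preprint \cite{OAI}. Mockenhaupt \cite{Mock} proposed to approach restriction problems through a general majorant principle. For arbitrary sets of integers, Green and Ruzsa \cite{GR} (at $q=3$) and Mockenhaupt and Schlag \cite{MS} (at all non-even $q>2$) showed that this principle fails by a power. Their sets are products of small examples and do not come from surfaces. Green and Ruzsa point out that the question matters most for naturally occurring sets, such as those arising from surfaces in Euclidean space. The Knapp-type fractal measures of \cite{HaL} and \cite{FHR} show that the general $L^2$ restriction theorem is sharp, but the obstructions found there do not go beyond \eqref{e:int} for bounded $f$. We know of no earlier smooth surface on which \eqref{e:int} holds and \eqref{e:ext} fails. Our results leave untouched the restriction conjecture for the sphere, and also the endpoint majorant inequality for the sphere asked about in \cite{GR}.

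The method has a parallel in the work of Bennett, Bez and Carbery \cite{BBC} on heat-flow and the Hausdorff--Young inequality. They choose a three-point measure $\mu$ so that additive relations with fewer than $q/2+1$ terms on one side contribute nothing to the first Fourier coefficient of $|\widehat\mu|^q$. The longer relations then give that coefficient a sign which is impossible for even $q$. They carry this to the real line by placing a fixed gaussian at each point of $\mu$. Our construction has two analogous steps, with a surface in place of the three points. On $\Sigma$ the phase $|z|^2$ cancels from every relation with $n$ terms on each side, and in the range of Theorem \ref{t:quad} where the principle fails, $n$ is the largest integer below $q/2+1$. We then obtain a hypersurface by placing a fixed flat cap at each point of the surface.

Three other influences should be recorded. Testing on a rapidly oscillating quadratic phase is in the spirit of Bourgain's counterexamples for variable coefficient operators \cite{Bourgain}. That perturbing a real phase can worsen the decay of an oscillatory integral goes back to Varchenko \cite{Varchenko}. Deducing an $L^q$ lower bound from one at a larger even exponent is a step also used in \cite{HaL}.

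\section*{Proof of Theorems \ref{t:main} and \ref{t:quad}}

Both theorems rest on the quadratic surfaces, so we treat these first. We write $\langle x\rangle=(1+|x|^2)^{1/2}$. Implicit constants may depend on the surface, the exponent and the cutoff functions, but not on the parameter $R\geq 0$ below or on the frequency variables. We shall use the fact that
\begin{equation}\label{e:loc}
\widehat\nu\in L^q,\quad g\in C_c^\infty(\R^d)\qquad\Longrightarrow\qquad\widehat{g\nu}=\widehat g*\widehat\nu\in L^q.
\end{equation}
It allows us to check \eqref{e:int} with a convenient density, such as a gaussian.

To reach every exponent we need a slightly larger family of surfaces. Fix $l\geq1$ and let $z$ range over the $n\times l$ matrices over $\F$, which we identify with $\R^N$, where $N=bnl$. Define $Q(z)$ by \eqref{e:Q}, so that Theorem \ref{t:quad} concerns $l=1$. Give $V$ the inner product $t\cdot s=\operatorname{Re}\tr(ts)$, and note that
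\[
m:=\dim V=(n-1)(1+bn/2)\geq b+1.
\]
For $\varphi\in L^1(\R^N)$ let
\[
E\varphi(\xi,t):=\int_{\R^N}\varphi(z)\,e(-\xi\cdot z-t\cdot Q(z))\,dz,\qquad(\xi,t)\in\R^N\times V.
\]
Put $G(z)=e^{-\pi|z|^2}$ and $f_R(z)=e^{-\pi iR|z|^2}$. For a Hermitian matrix $s$ with eigenvalues $x_1,\dots,x_n$ put $D(s)=\prod_j\langle x_j\rangle$. Finally, let
\[
a:=bl\Bigl(\frac q2-1\Bigr)\qquad\text{and}\qquad\kappa:=b(n-1)-a.
\]

\begin{lemma}\label{l:gauss}
For $t\in V$ and $R\geq0$,
\begin{equation}\label{e:exact}
\int_{\R^N}|E(f_RG)(\xi,t)|^q\,d\xi=q^{-N/2}D(t+RI)^{-a}.
\end{equation}
If $\varphi\in C_c^\infty(\R^N)$ is nonzero, then there is a constant $C_\varphi$ such that
\begin{equation}\label{e:lower}
\int_{|\xi|\leq C_\varphi(1+|t|+R)}|E(f_R\varphi)(\xi,t)|^q\,d\xi\gtrsim D(t+RI)^{-a}.
\end{equation}
\end{lemma}

\begin{proof}
Since $t$ has trace zero, $t\cdot Q(z)=\frac12\operatorname{Re}\tr(z^*tz)$. Hence
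\[
f_R(z)e(-t\cdot Q(z))=e^{-\pi iTz\cdot z},
\]
where $T$ is the real symmetric operator $z\mapsto(t+RI)z$ on $\R^N$. Its eigenvalues are those of $t+RI$, each repeated $bl$ times. Let $L=(1+T^2)^{-1/2}$, so that $\det L=D(t+RI)^{-bl}$. Diagonalising $T$ gives
\begin{equation}\label{e:modulus}
|E(f_RG)(\xi,t)|=(\det L)^{1/2}e^{-\pi|L\xi|^2},
\end{equation}
and \eqref{e:exact} follows by integration.

Now let $g(z)=\varphi(z)e^{-\pi iTz\cdot z}$, so that $\widehat g=E(f_R\varphi)(\cdot,t)$. The operators $L$ and $LT$ have norm at most $1$. Therefore
\[
4\pi^2\int|L\xi|^2|\widehat g(\xi)|^2\,d\xi=\int|L\nabla\varphi(z)-2\pi i\varphi(z)LTz|^2\,dz\lesssim1.
\]
By Chebyshev's inequality, at least half of $\|\widehat g\|_2^2=\|\varphi\|_2^2$ comes from an ellipsoid $\{|L\xi|\leq C_\varphi\}$. This ellipsoid has volume comparable to $(\det L)^{-1}$ and lies in the ball appearing in \eqref{e:lower}. H\"older's inequality bounds the integral of $|\widehat g|^q$ over it from below by a constant multiple of $(\det L)^{q/2-1}=D(t+RI)^{-a}$.
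\end{proof}

We next estimate integrals over $V$. The Weyl integration formula \cite[Proposition 4.1.1]{AGZ} states that the eigenvalue map sends Lebesgue measure on the Hermitian matrices over $\F$ to a constant multiple of
\[
\prod_{i<j}|x_i-x_j|^b\,dx.
\]
Adding a multiple of $I$ leaves this product unchanged. So the same formula holds, with a constant independent of $R$, between the matrices of trace $nR$ and the hyperplane $\sum_jx_j=nR$.

\begin{lemma}\label{l:upper}
Suppose that $\kappa<b-1$, that $\theta\geq0$ and that $\delta:=\theta+b-1-2\kappa>0$. Then for all $R\geq0$,
\[
\int_{t\in V,\ |t|\geq3n^2R}D(t+RI)^{-a}\langle t\rangle^{-\theta}\,dt\lesssim\langle R\rangle^{-\delta}.
\]
\end{lemma}

\begin{proof}
Order the eigenvalues of $t+RI$ so that $|x_1|\geq\dots\geq|x_n|$. In the region of integration $t$ has operator norm at least $3nR$. Hence $|x_1|\geq2nR$ and $|t|\geq|x_1|-R\geq|x_1|/2$. Since $\sum_jx_j=nR$, we also have
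\[
(n-1)|x_2|\geq|x_1|-nR\geq|x_1|/2.
\]
Thus $\langle x_1\rangle$ and $\langle x_2\rangle$ are comparable, and $\langle t\rangle\gtrsim\langle x_2\rangle\gtrsim\langle R\rangle$.

We use $x_2,\dots,x_n$ as coordinates on the hyperplane, and the bound $|x_i-x_j|\leq2\langle x_i\rangle$ for $i<j$. As $b(n-i)-a=\kappa-b(i-1)$, the integral is at most a constant multiple of
\[
\int_{\langle x_2\rangle\gtrsim\langle R\rangle}\langle x_2\rangle^{2\kappa-b-\theta}\,dx_2\;\prod_{i=3}^n\int_\R\langle x_i\rangle^{\kappa-b(i-1)}\,dx_i.
\]
The first exponent equals $-1-\delta$, and each of the others is less than $-1$.
\end{proof}

When $R=0$, the proof uses the fact that a matrix of trace zero cannot have one eigenvalue much larger than all the others. For $R>0$ the matrix $t+RI$ can have rank one, and this is the source of the growth we are looking for. We detect that growth through the additive structure of $\Sigma$.

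\begin{lemma}\label{l:relations}
Let $l=1$. There is a continuous function $h:\F^n\times V\to\R$ such that, for all $z_1,\dots,z_n\in\F^n$,
\[
\sum_{i=1}^n|z_i|^2=h\Bigl(\sum_{i=1}^nz_i,\ \sum_{i=1}^nQ(z_i)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $z_0=\frac1n\sum_{i=1}^nz_i$, and consider
\[
X:=\sum_{i=1}^n(z_i-z_0)(z_i-z_0)^*=\sum_{i=1}^nz_iz_i^*-nz_0z_0^*.
\]
This matrix is positive semidefinite. The vectors $z_i-z_0$ sum to zero, so they do not span $\F^n$, and the least eigenvalue of $X$ is $0$. It follows that $-\frac1n\tr X$ is the least eigenvalue of
\[
X-\frac{\tr X}{n}I=2\sum_{i=1}^nQ(z_i)-2nQ(z_0).
\]
Hence $\tr X$ is a continuous function of $z_0$ and $\sum_{i=1}^nQ(z_i)$, and so is $\sum_{i=1}^n|z_i|^2=\tr X+n|z_0|^2$.
\end{proof}

\begin{lemma}\label{l:growth}
If $\kappa>0$ then, for all large $R$,
\[
\int_{t\in V,\ |t|\leq3n^2R}D(t+RI)^{-a}\,dt\gtrsim R^\kappa.
\]
\end{lemma}

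\begin{proof}
Neither $V$ nor $D$ depends on $l$. We first consider the auxiliary case $l=1$, $q=2n$, in which $a$ takes the value $a_0:=b(n-1)$ and $\kappa$ takes the value $0$. Let $\mu$ be the image of $G(z)\,dz$ on $\Sigma$. By \eqref{e:exact} and Lemma \ref{l:upper} with $R=\theta=0$, we have $\widehat\mu\in L^{2n}$. So the $n$-fold convolution $\mu^{*n}$ has a density in $L^2$. Lemma \ref{l:relations} gives
\[
(f_R\mu)^{*n}=e^{-\pi iRh}\mu^{*n}.
\]
By Plancherel's theorem, $\|\widehat{f_R\mu}\|_{2n}$ is therefore independent of $R$. In view of \eqref{e:exact}, there is $c_0\in(0,\infty)$ such that
\[
\int_VD(t+RI)^{-a_0}\,dt=c_0\qquad\text{for all }R\geq0.
\]
By Lemma \ref{l:upper}, the region $|t|\geq3n^2R$ contributes $O(R^{1-b})$. For large $R$ the region $|t|\leq3n^2R$ thus contributes at least $c_0/2$.

We return to the given $a=a_0-\kappa$. The matrix $t+RI$ has trace $nR$, so $D(t+RI)\geq R$. Consequently $D(t+RI)^{-a}\geq R^\kappa D(t+RI)^{-a_0}$, and the lemma follows.
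\end{proof}

We can now prove Theorem \ref{t:quad}. Here $l=1$ and $\kappa=b(n-q/2)$. Write $\omega(z)\,dz$ for the measure $\sigma$ in the coordinate $z$.

If $q>2n-1+1/b$ then $2\kappa<b-1$. So \eqref{e:exact} and Lemma \ref{l:upper}, with $R=\theta=0$, show that $EG\in L^q$, and \eqref{e:int} follows from \eqref{e:loc}. In particular $\widehat\sigma\in L^{2n}$, and the Appendix gives \eqref{e:ext} for all $q\geq2n$.

If $2<q<2n$ then $\kappa>0$. Choose a nonzero $\varphi\in C_c^\infty$ with $0\leq\varphi\leq\omega$, and let $f=f_R\varphi/\omega$, with $f=0$ where $\omega=0$. Then $|f|\leq1$, while \eqref{e:lower} and Lemma \ref{l:growth} give $\|\widehat{f\sigma}\|_q^q\gtrsim R^\kappa$. Hence \eqref{e:ext} fails.

Finally, if $n=2$ then $t$ has eigenvalues $\pm|t|/\sqrt2$, and \eqref{e:modulus} gives $|EG(\xi,t)|\lesssim(1+|\xi|+|t|)^{-b}$. Convolution with a Schwartz function preserves this bound, and $\dim\Sigma=2b$. This completes the proof of Theorem \ref{t:quad}.

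\medskip

We turn to hypersurfaces. For integers $M,K\geq1$ and $J\geq0$ let
\[
S:=\bigl\{(z,y,v,|y-Q(z)|^{2M}+|v|^{2K}):z\in\R^N,\ y\in V,\ v\in\R^J\bigr\}.
\]
In the coordinates $(z,w,v)$, where $w=y-Q(z)$, a point of $S$ is
\[
(z,Q(z),0,0)+(0,w,v,|w|^{2M}+|v|^{2K}).
\]
So $S$ is swept out by translating a fixed cap along the quadratic surface, and Fourier transforms of product densities factorise. We denote the dual variable by $\zeta=(\xi,t,\eta,\lambda)$. The cap will have the effect of inserting a weight $\langle t\rangle^{-\theta}$, where
\[
\epsilon:=\frac{J(q-1)}{2K}\qquad\text{and}\qquad\theta:=mq-2M(1-\epsilon).
\]
We claim that $S$ has properties (i) and (ii) of Theorem \ref{t:main}, with $\gamma=(\kappa-\theta)/(2M)$, provided that
\begin{equation}\label{e:param}
\epsilon<1,\qquad K(q-2)>q-1,\qquad\max\{0,\,2\kappa-b+1\}<\theta<\kappa.
\end{equation}
The last condition forces $0<\kappa<b-1$.

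Let us first check that \eqref{e:param} can be arranged. Take $\F=\HH$, so that $b=4$. Let $\tau$ be the fractional part of $q/2$. Since $q$ is not an even integer, $\tau>0$. Let $l$ be the least positive integer with $l\tau>1/4$. Then $l\tau<1$, because either $l=1$, or else $\tau\leq1/4$ and $l\tau\leq1/2$. Take $n=1+\lceil l(q/2-1)\rceil\geq2$. Then
\[
\kappa=4(1-l\tau)\in(0,3),
\]
so the values of $\theta$ permitted by \eqref{e:param} form a nonempty open subinterval of $(0,3)$. Fix $M$ with $2M>mq$. As $\epsilon$ runs over $(0,1)$, the number $\theta$ runs over $(mq-2M,mq)$, which contains $(0,3)$. The numbers $J(q-1)/(2K)$ with $K(q-2)>q-1$ are dense in $(0,\infty)$, so suitable $J$ and $K$ exist.

The example \eqref{e:eight} is, after a linear change of coordinates, the case $\F=\C$, $n=2$, $l=1$, $M=5$, $J=0$, in which $K$ plays no role. There $\kappa=4-q$ and $\theta=3q-10$, and \eqref{e:param} reduces to $17/5<q<7/2$.

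We now prove (i). Let $\chi$ denote a smooth radial function, on $V$ or on $\R^J$, which equals $1$ on the ball of radius $r$ and vanishes outside the ball of radius $2r$. By \eqref{e:loc} it is enough to treat the measure $\sigma_0$ with density $G(z)\chi(w)\chi(v)$, for each fixed $r$. We have
\[
\widehat{\sigma_0}(\xi,t,\eta,\lambda)=EG(\xi,t)\,A(t,\lambda)\,B(\eta,\lambda),
\]
where
\begin{align*}
A(t,\lambda)&:=\int_V\chi(w)\,e(-t\cdot w-\lambda|w|^{2M})\,dw,\\
B(\eta,\lambda)&:=\int_{\R^J}\chi(v)\,e(-\eta\cdot v-\lambda|v|^{2K})\,dv,
\end{align*}
and $B=1$ if $J=0$.

\begin{lemma}\label{l:cap}
If \eqref{e:param} holds, then
\[
W(t):=\int_\R\int_{\R^J}|A(t,\lambda)B(\eta,\lambda)|^q\,d\eta\,d\lambda\lesssim\langle t\rangle^{-\theta}.
\]
\end{lemma}

\begin{proof}
Define $A_0$ and $B_0$ in the same way as $A$ and $B$, with $\chi$ replaced by $\chi-\chi(2\,\cdot)$. By dyadic decomposition and rescaling,
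\begin{align*}
A(t,\lambda)&=\sum_{j\geq0}2^{-jm}A_0(2^{-j}t,2^{-2Mj}\lambda),\\
B(\eta,\lambda)&=\sum_{j\geq0}2^{-jJ}B_0(2^{-j}\eta,2^{-2Kj}\lambda)\qquad(J\geq1).
\end{align*}
The Hessians of $|w|^{2M}$ and $|v|^{2K}$ are nonsingular away from the origin. The decay estimate for hypersurfaces of nonvanishing Gaussian curvature \cite[Chapter VIII, \S3.1]{Stein} therefore gives
\[
|A_0(t,\lambda)|\lesssim(1+|t|+|\lambda|)^{-m/2},\qquad|B_0(\eta,\lambda)|\lesssim\langle\lambda\rangle^{-J/2}.
\]
We shall also use the elementary bound
\begin{equation}\label{e:sum}
\sum_{j\geq0}u^{j\alpha}\langle u^jx\rangle^{-\beta}\lesssim\langle x\rangle^{-\alpha}\qquad(0<u<1,\ 0<\alpha<\beta),
\end{equation}
which follows by splitting the sum where $u^j|x|$ passes $1$.

Suppose that $J\geq1$. By Plancherel's theorem $\|B_0(\cdot,\lambda)\|_2$ is constant in $\lambda$, so $\|B_0(\cdot,\lambda)\|_q^q\lesssim\langle\lambda\rangle^{-J(q-2)/2}$. Hence
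\[
\|B(\cdot,\lambda)\|_q\lesssim\sum_{j\geq0}(2^{-2Kj})^{\epsilon/q}\langle2^{-2Kj}\lambda\rangle^{-J(q-2)/(2q)}\lesssim|\lambda|^{-\epsilon/q}.
\]
Here \eqref{e:sum} applies because $K(q-2)>q-1$ is the same as $\epsilon<J(q-2)/2$. When $J=0$ we have $\epsilon=0$, and the resulting bound is trivial.

Since $0\leq\epsilon<1$ and $mq/2>1$,
\[
\int_\R|A_0(t,\lambda)|^q|\lambda|^{-\epsilon}\,d\lambda\lesssim\langle t\rangle^{-(mq/2-1)}.
\]
Minkowski's inequality and a change of variable in $\lambda$ now give
\[
W(t)^{1/q}\lesssim\Bigl(\int_\R|A(t,\lambda)|^q|\lambda|^{-\epsilon}\,d\lambda\Bigr)^{1/q}\lesssim\sum_{j\geq0}2^{-j\theta/q}\langle2^{-j}t\rangle^{-(mq/2-1)/q}.
\]
As $m\geq b+1$ and $q>2$, we have $0<\theta<b-1<mq/2-1$. So \eqref{e:sum} finishes the proof.
\end{proof}

Combining \eqref{e:exact} with Lemma \ref{l:cap}, we find that
\[
\|\widehat{\sigma_0}\|_q^q=q^{-N/2}\int_VD(t)^{-a}W(t)\,dt\lesssim\int_VD(t)^{-a}\langle t\rangle^{-\theta}\,dt.
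\]
This is finite by Lemma \ref{l:upper} with $R=0$, since $\kappa<b-1$ and $\theta>2\kappa-b+1$. This proves (i).

For (ii), write $\sigma$ as $\omega(z,w,v)\,dz\,dw\,dv$, with $\omega(0)>0$. Choose $r_0>0$ and a nonzero $\varphi\in C_c^\infty(\R^N)$ such that $0\leq\varphi(z)\leq\omega(z,w,v)$ whenever $|w|,|v|\leq r_0$. For a small constant $c_1>0$ and large $R$ let
\[
\Omega_R:=\{(w,v):|w|\leq c_1R^{-1},\ |v|\leq c_1R^{-M/K}\}.
\]
Define $f=f_R(z)\varphi(z)\mathbf 1_{\Omega_R}(w,v)/\omega$, with $f=0$ where $\omega=0$. Then $|f|\leq1$, and
\[
\widehat{f\sigma}(\xi,t,\eta,\lambda)=E(f_R\varphi)(\xi,t)\int_{\Omega_R}e\bigl(-t\cdot w-\eta\cdot v-\lambda(|w|^{2M}+|v|^{2K})\bigr)\,dw\,dv.
\]
Consider the frequencies with
\[
|\xi|\leq C_\varphi(1+|t|+R),\qquad|t|\leq3n^2R,\qquad|\eta|\leq R^{M/K},\qquad|\lambda|\leq R^{2M}.
\]
They lie in a ball of radius $CR^{2M}$ about the origin. If $c_1$ is small enough, then at these frequencies the argument of $e(\cdot)$ has modulus at most $1/10$ on $\Omega_R$. The last integral then has modulus $\gtrsim R^{-m-JM/K}$. We integrate in $\eta$ and $\lambda$, then in $\xi$ using \eqref{e:lower}, and finally in $t$ using Lemma \ref{l:growth}. The result is
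\[
\int_{|\zeta|\leq CR^{2M}}|\widehat{f\sigma}(\zeta)|^q\,d\zeta\gtrsim R^{-q(m+JM/K)}\,R^{JM/K+2M}\,R^\kappa=R^{\kappa-\theta}.
\]
Taking $\varrho=CR^{2M}$ gives (ii), and Theorem \ref{t:main} is proved.

\section*{Appendix: Even exponents}

Let $k$ be a positive integer and let $\sigma$ be a finite positive measure with $\widehat\sigma\in L^{2k}(\R^d)$. By Plancherel's theorem, $\sigma^{*k}$ has a density in $L^2$. If $|f|\leq1$, then the total variation measure of $(f\sigma)^{*k}$ is at most $\sigma^{*k}$. Hence $(f\sigma)^{*k}$ also has a density in $L^2$, and
\[
\|\widehat{f\sigma}\|_{2k}^{2k}=\|(f\sigma)^{*k}\|_2^2\leq\|\sigma^{*k}\|_2^2=\|\widehat\sigma\|_{2k}^{2k}.
\]
Since $|\widehat{f\sigma}|\leq\sigma(\R^d)$, the estimate \eqref{e:ext} follows for every $q\geq2k$.

In particular, \eqref{e:int} at any exponent implies \eqref{e:ext} from the next even integer onwards. On the surfaces of Theorem \ref{t:quad}, the failure of \eqref{e:ext} continues right up to that integer.

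\end{document}
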